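# The spectrum of the $p$-Laplacian is discrete and simple on almost every planar domain

Claude

*Autonomous unpublished manuscript*

## Abstract

We study the set of all Dirichlet eigenvalues of the $p$-Laplacian with $p\neq2$. For every such $p\in(1,\infty)$ and almost every smooth deformation of a bounded planar domain, we prove that this set is a sequence tending to infinity and that each eigenvalue is simple and nondegenerate. In dimension $N\ge3$ and for $p>N$, we prove that the spectrum of almost every domain is countable and simple. In particular, the nonresonance condition in Amann–Zehnder type theorems holds for almost every domain. The proof combines a Fredholm theory for the linearization at sign-changing eigenfunctions, a Sard lemma which needs only tangent cones, and a free boundary analysis of critical sets which disconnect the domain.

## Notation

- Domains $\Omega\subset\mathbb R^N$ are bounded and connected, with $C^\infty$ boundary and outer normal $\mathbf n$. Integrals are over $\Omega$ unless stated otherwise.
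- We put $p'=p/(p-1)$. We write $\alpha\approx\beta$ if $C^{-1}\beta\le\alpha\le C\beta$.
- For scalars or vectors, $a(s)=|s|^{p-2}s$ and $\Phi(s,t)=(|s|+|t|)^{p-2}|t|^2$. We use the standard inequalities (see [DE])
$$\int_0^1Da(s+\tau t)\,d\tau\approx(|s|+|t|)^{p-2}I,\qquad \Phi(s,t_1+t_2)\le C\Phi(s,t_1)+C\Phi(s,t_2),$$
$$|a(s+t_1)-a(s)|\,|t_2|\le\varepsilon\,\Phi(s,t_1)+C_\varepsilon\Phi(s,t_2).$$

## 1. The eigenvalue problem and main results

We consider the problem
$$-\Delta_pu=\lambda|u|^{p-2}u\ \text{ in }\Omega,\qquad u=0\ \text{ on }\partial\Omega. \tag{1.1}$$
The spectrum $\sigma_p(\Omega)$ is the closed set of those $\lambda$ for which (1.1) has a weak solution $u\in W^{1,p}_0(\Omega)\setminus\{0\}$. An eigenvalue is *simple* if any two of its eigenfunctions are proportional.

Anane [An] and Lindqvist [Lin] proved that the first eigenvalue is simple and isolated, and Anane and Tsouli [AT] characterized the second one. Unbounded sequences of eigenvalues are given by several minimax schemes [GP, DR, PAO]. Recently Bobkov [Bo] showed that, for $p>2$ close to $2$, the sequence defined by the genus misses an eigenvalue of certain rectangles. As he recalls, for $p\ne2$ and $N\ge2$ it is not known whether the spectrum is discrete, or even countable. The countability theorems of Fučík, Nečas, Souček and Souček [FNSS] require assumptions which the $p$-Laplacian does not satisfy. On finite graphs the spectrum is finite, by a theorem of Colbrook [Co], while a subhomogeneous variant of (1.1) can have nondiscrete spectrum on a disconnected set [BF].

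The question matters for existence theory. The Amann–Zehnder type theorems of [CDV], and their versions for systems in Borgia's thesis [B, Chapter 3], assume either that the slope of the nonlinearity at infinity is not an eigenvalue, or an additional condition at resonance. Little is known about when the first alternative holds above the second eigenvalue, and the structure of the spectrum is singled out as an open problem in [B, Chapter 4].

For $p=2$, Micheletti [Mi] and Uhlenbeck [U] proved that a generic domain has simple spectrum. Saut and Temam [ST] obtained genericity theorems for nonlinear, nondegenerate elliptic equations. Here we prove a theorem of this kind for (1.1), including discreteness.

Fix a domain $\Omega_0$ and fields $\xi_j\in C_c^\infty(\mathbb R^N;\mathbb R^N)$, $j\ge1$, whose span is dense in $C^1(\overline\Omega_0;\mathbb R^N)$ and which satisfy $\sum_j\|\xi_j\|_{C^j}\le1/2$. For $\theta\in\Theta=[-1,1]^{\mathbb N}$ put
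$$h_\theta=\mathrm{id}+\sum_j\theta_j\xi_j,\qquad\Omega_\theta=h_\theta(\Omega_0).$$
Each $h_\theta$ is a smooth diffeomorphism of $\mathbb R^N$. "Almost every" refers to the product of the uniform probability measures on $[-1,1]$.

**Theorem 1.1.** *Let $N=2$ and $1<p<\infty$, $p\ne2$. For almost every $\theta$, the spectrum $\sigma_p(\Omega_\theta)$ is an increasing sequence tending to $+\infty$, and every eigenvalue is simple.*

**Theorem 1.2.** *Let $p>N\ge3$. For almost every $\theta$, the spectrum $\sigma_p(\Omega_\theta)$ is countable and every eigenvalue is simple. Moreover, an eigenvalue is isolated unless its eigenfunction vanishes on a nonempty open set.*

The linearization of (1.1) at an eigenfunction $u$ is defined in Section 2. Its kernel always contains $u$.

**Theorem 1.3.** *Let $p$ and $N$ be as in Theorem 1.1 or Theorem 1.2.*

*(i) For almost every $\theta$, the linearization at each eigenfunction $u$ on $\Omega_\theta$ has finite Morse index and kernel $\mathbb Ru$.*

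*(ii) For every $\bar\lambda\in\mathbb R$, the set $\{\theta:\bar\lambda\notin\sigma_p(\Omega_\theta)\}$ is open and has full measure.*

Sets of full measure are dense in $\Theta$. Hence every smooth planar domain is a $C^\infty$ limit of domains with discrete and simple spectrum. To our knowledge, no domain of dimension $N\ge2$ was previously known to have countable spectrum for any $p\neq2$. The theorems say nothing about a prescribed domain such as the disc, and the range $p\le N$, $N\ge3$, is not covered.

The usual transversality method meets three obstacles.

First, the linearized operator degenerates on the critical set of $u$. Its spectral theory is known for positive solutions [DS, CES] (see also [CDS]), but points where $u$ and $\nabla u$ both vanish need new estimates. We prove two Hardy type inequalities for this purpose.

Second, we have no smooth manifold of solutions. We show only that the solution set has a finite dimensional tangent cone at each point, which is enough for a Sard lemma. Increments are measured with the function $\Phi$, in the spirit of Figalli and Zhang [FZ].

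Third, the critical set may disconnect the domain, as it does for higher radial eigenfunctions in a ball. Classical unique continuation then does not carry information from $\partial\Omega$ to the inner region. We prove that a separating critical set contains a Lipschitz ridge, and that keeping this ridge imposes infinitely many conditions on the domain.

The plan of the paper is the following. Sections 2, 3 and 4 treat these three points in turn, and Section 5 contains the proofs of the theorems. Appendix A describes the singular zeros of planar eigenfunctions.

## 2. The linearized operator

From now on, either $N=2$ and $1<p<2$, or $p>N\ge2$. For an eigenpair $(\lambda,u)$ on $\Omega$ we put
$$g=|\nabla u|,\quad G=(g^2+u^2)^{1/2},\quad X=a(\nabla u),\quad A=Da(\nabla u),\quad f=\lambda a(u),\quad V=\lambda(p-1)|u|^{p-2},$$
$$Z=\{x\in\overline\Omega:g=0\},\qquad S=S(u)=\{x\in\overline\Omega:G=0\}.$$
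We use the following known results.

**(R1)** We have $u\in C^{1,\alpha}(\overline\Omega)$, with a bound depending only on $p$, on the size and regularity of $\Omega$, and on upper bounds for $\lambda$ and $\|u\|_p$ [Lin, Lie]. By Schauder theory, $u\in C^2(\overline\Omega\setminus Z)$ and $u$ is smooth where $ug\ne0$. In $\Omega\setminus Z$ we have, weakly,
$$-\operatorname{div}(A\nabla\partial_iu)=V\partial_iu. \tag{2.1}$$

**(R2)** If $v\in W^{1,p}_{\rm loc}$ and $\Delta_pv\in L^2_{\rm loc}$, then $a(\nabla v)\in W^{1,2}_{\rm loc}$ [CM]. Since $DX=0$ a.e. on $Z$, it follows that $|Z\setminus S|=0$. Since $X$ is also continuous, an open set $O$ satisfies $-\operatorname{div}(X1_O)=f1_O$ in any open set in which $\partial O\subset Z$.

**(R3)** For every $\xi\in C^1(\overline\Omega;\mathbb R^N)$, the Pohozaev identity holds [DMS]:
$$\int(g^p-\lambda|u|^p)\operatorname{div}\xi-p\,(D\xi\,X)\cdot\nabla u=-(p-1)\int_{\partial\Omega}g^p\,\xi\cdot\mathbf n.$$
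The choice $\xi=x$ shows that $g\not\equiv0$ on $\partial\Omega$.

**(R4)** Let $\mathcal A$ be symmetric, bounded and uniformly elliptic. A solution of $-\operatorname{div}(\mathcal A\nabla\psi)=c\psi$ in a ball which vanishes on a nonempty open set vanishes identically, provided that $\mathcal A$ is Lipschitz and $c$ is bounded [GL], or that $N=2$ and $c\in L^q$ with $q>1$ [Al].

If $p<2$, then $V\in L^q_{\rm loc}(\overline\Omega\setminus S)$ for $1<q<1/(2-p)$. The next lemma is proved in Appendix A.

**Lemma 2.1.** *Let $N=2$ and $1<p<\infty$. Then $S$ is finite. For each $x_0\in S$ there are $r_0,\kappa,C>0$ such that*
$$0<g(x)\le C\Big(\frac{|x-x_0|}{|y-x_0|}\Big)^{\kappa}g(y)$$
*whenever $x,y\in\overline\Omega\cap B_{r_0}(x_0)$ and $0<|x-x_0|\le4|y-x_0|$.*

Let $m=G$ if $p>2$ and $m=|u|$ if $p<2$, and put
$$\|\varphi\|_u^2=\int g^{p-2}|\nabla\varphi|^2+m^{p-2}\varphi^2 .$$
If $p>2$, let $H_u$ be the Hilbert space obtained by completing $C^\infty_c(\Omega)$ in this seminorm. If $p<2$, let $H_u=\{\varphi\in W^{1,2}_0(\Omega):\|\varphi\|_u<\infty\}$. In both cases an element of $H_u$ is determined by its restriction to $\Omega\setminus Z$, by (R2) and Lemma 2.1. The *linearization* at $u$ is the form
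$$Q(\varphi,\psi)=\int A\nabla\varphi\cdot\nabla\psi-V\varphi\psi$$
on $H_u$. We denote its kernel by $K$. Since $A\nabla u=(p-1)X$, we have $u\in K$.

**Lemma 2.2.** *Let $N=2$, $p<2$ and $x_0\in S$. Given $w\in W^{1,2}_0(\Omega)$, put $t^2=\int\Phi(g,\nabla w)$. There is a constant $\bar w$ such that*
$$|\bar w|\le C(t+t^{2/p}),\qquad \int_{\Omega\cap B_r(x_0)}\Phi(u,w-\bar w)\le Cr^pt^2\quad\text{for }r\le r_0 .$$
*If $x_0\in\partial\Omega$, then $\bar w=0$. The constants $C$ and $r_0$ do not depend on $w$.*

*Proof.* We may assume $t>0$. Extend $w$ by zero. Put $r_k=2^{-k}r_0$ and $E_k=\{r_k/4<|x-x_0|<r_k\}$. By Lemma 2.1, $g\approx g_k$ on $E_k\cap\Omega$, for numbers $g_k$ with $g_{k+j}\le C2^{-\kappa j}g_k$.

The functions $u(x_0+r_k\,\cdot)/(r_kg_k)$ are locally bounded and solve (1.1) with bounded eigenvalue. They are therefore locally bounded in $C^{1,\alpha}$, and their gradients are bounded away from zero on the unit annulus. Hence
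$$\int_{E_k\cap\Omega}|u|^{-s}\le C_s\,r_k^2\,(r_kg_k)^{-s}\qquad\text{for }0<s<1. \tag{2.2}$$

Let $b_k$ be the mean of $w$ on $E_k$ if $x_0\in\Omega$, and let $b_k=0$ otherwise. In the second case $w$ vanishes on a fixed fraction of $E_k$. In both cases $|w-b_k|\le C(I_1F_1+I_1F_2)$ on $E_k$. Here $I_1$ is the Riesz potential, and $F_1$, $F_2$ are the restrictions of $|\nabla w|$ to the parts of $E_k$ where $|\nabla w|\le g$ and $|\nabla w|>g$. Put
$$\alpha_k=t\,g_k^{1-p/2},\qquad\beta_k=t^{2/p}r_k^{1-2/p}.$$
Then $\|F_1\|_2\le C\alpha_k$ and $\|F_2\|_p\le Ct^{2/p}$. Thus every $L^s$ mean of $I_1F_1$ on $E_k$, $s<\infty$, is at most $C_s\alpha_k$, and the $L^p$ mean of $I_1F_2$ is at most $C\beta_k$. Observe that
$$\Phi(u,y)\le\min\{|u|^{p-2}y^2,|y|^p\},\qquad r_k^2(r_kg_k)^{p-2}\alpha_k^2=r_k^2\beta_k^p=r_k^pt^2 . \tag{2.3}$$
By (2.2), (2.3) and Hölder's inequality,
$$\int_{E_k\cap\Omega}\Phi(u,w-b_k)\le Cr_k^pt^2,\qquad|b_k-b_{k+1}|\le C(\alpha_k+\beta_k).$$

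The $\alpha_k$ decay geometrically and the $\beta_k$ grow geometrically. Let $k_*$ be the first index with $\alpha_k\le\beta_k$, and put $\bar w=b_{k_*}$. Then $|b_k-\bar w|\le C\alpha_k$ for $k\le k_*$, and $|b_k-\bar w|\le C\beta_k$ for $k\ge k_*$. In either case (2.2) and (2.3) give $\int_{E_k\cap\Omega}\Phi(u,b_k-\bar w)\le Cr_k^pt^2$. Summing over $k$ proves the second estimate. Finally, $|\bar w|\le|b_0|+C\alpha_0$ and $|b_0|\le C\|\nabla w\|_1\le C(t+t^{2/p})$. ∎

**Proposition 2.3.** *The embedding of $H_u$ into $L^2(m^{p-2}dx)$ is compact. Consequently $Q$ is positive definite on a subspace of finite codimension, $\dim K<\infty$, and the equation $Q(\psi,\cdot)=F$ is solvable for every $F\in H_u^*$ which annihilates $K$.*

*Proof.* *The case $p<2$.* Let $x_0\in S$ and $\varphi\in H_u$. Apply Lemma 2.2 to $w=\varepsilon\varphi$, divide by $\varepsilon^2$ and use Fatou's lemma. We obtain a constant $\bar\varphi$ with
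$$|\bar\varphi|\le C\|\varphi\|_u,\qquad\int_{\Omega\cap B_r(x_0)}|u|^{p-2}(\varphi-\bar\varphi)^2\le Cr^p\|\varphi\|_u^2 .$$
If $|u|^{p-2}$ is not integrable near $x_0$, then necessarily $\bar\varphi=0$. In either case $\int_{\Omega\cap B_r(x_0)}|u|^{p-2}\varphi^2\le o(1)\|\varphi\|_u^2$ as $r\to0$, uniformly in $\varphi$. Away from $S$ the weight is in $L^q$ with $q>1$, and Rellich's theorem applies.

*The case $p>N$.* In $\Omega\setminus Z$ put
$$J=\sum_iA\nabla\partial_iu\cdot\nabla\partial_iu\approx g^{p-2}|D^2u|^2,\qquad J_0=A\nabla g\cdot\nabla g\le J .$$
We need a refined Kato inequality, well known for $p$-harmonic functions (see for instance [Sa]). In a frame with $e_1=\nabla u/g$,
$$g^{2-p}J_0=(p-1)u_{11}^2+\sum_{j\ge2}u_{1j}^2,\qquad g^{2-p}(J-J_0)=(p-1)\sum_{j\ge2}u_{1j}^2+\sum_{i,j\ge2}u_{ij}^2 .$$
By the equation, the last sum is at least $((p-1)u_{11}+fg^{2-p})^2/(N-1)$. Since $p>N$, there is $\delta>0$ with $J\ge(2+\delta)J_0-Cf^2g^{2-p}$. Using this where $g\ge G/2$, and $J_0\le J$ elsewhere, we get
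$$J-2g^2G^{-2}J_0\ge cJ-CG^p. \tag{2.4}$$

Let $\varphi\in C_c^\infty(\Omega)$, and let $k:[0,\infty)\to[0,1]$ be smooth, nondecreasing and zero near $0$. Test (2.1) with $\varphi^2k(g)G^{-2}\partial_iu$ and sum over $i$. The term containing $k'$ is nonnegative and can be dropped. We obtain
$$\int\varphi^2\frac{k(g)}{G^2}\Big(J-2\frac{g^2}{G^2}J_0\Big)\le\int V\varphi^2+C\int k(g)\frac{J^{1/2}|\varphi|}{G}\Big(g^{\frac{p-2}2}|\nabla\varphi|+G^{\frac{p-2}2}|\varphi|\Big).$$
Using (2.4) and letting $k\uparrow1$, we arrive at the Hardy inequality
$$\int_{\Omega\setminus Z}JG^{-2}\varphi^2\le C\|\varphi\|_u^2. \tag{2.5}$$

Let $\varepsilon$ be small. The equation gives $J\ge cf^2g^{2-p}\ge c\,\varepsilon^{2-p}G^p$ on $\{0<g<2\varepsilon G\}$. Since $|Z\setminus S|=0$, (2.5) yields
$$\int_{\{g<2\varepsilon G\}}G^{p-2}\varphi^2\le C\varepsilon^{p-2}\|\varphi\|_u^2 .$$
Let $\zeta$ be a smooth cutoff, equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. The function $\zeta(g/\varepsilon G)\,G^{(p-2)/2}\varphi$ is continuous, vanishes on $S$ and is $C^1$ off $S$. By (2.5), its $W^{1,2}_0$ norm is at most $C_\varepsilon\|\varphi\|_u$. Thus the map $\varphi\mapsto G^{(p-2)/2}\varphi$ from $H_u$ to $L^2$ is a norm limit of compact operators.

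The remaining assertions hold because $Q$ is a compact perturbation of a coercive form. ∎

For $\xi\in C^1(\overline\Omega;\mathbb R^N)$ we define
$$\ell_\xi(\psi)=\int(X\cdot\nabla\psi-f\psi)\operatorname{div}\xi-(D\xi\,X+A\,D\xi^T\nabla u)\cdot\nabla\psi .$$
Then $|\ell_\xi(\psi)|\le C\|\xi\|_{C^1}\|\psi\|_u$, and by (R3)
$$\ell_\xi(u)=-(p-1)\int_{\partial\Omega}g^p\,\xi\cdot\mathbf n. \tag{2.6}$$

**Lemma 2.4.** *Let $O\subset\overline\Omega\setminus Z$ be relatively open and connected, with $O\cap\partial\Omega\ne\emptyset$. Let $\psi\in H_u$ solve $-\operatorname{div}(A\nabla\psi)=V\psi$ in $O\cap\Omega$. If $\ell_\xi(\psi)=0$ for all $\xi$ supported in some neighbourhood of $\partial\Omega$, then $\psi=0$ in $O$.*

*Proof.* Let $B$ be a small ball centred at a point of $O\cap\partial\Omega$, and let $\xi$ be supported in $B$. For $\psi_0\in C_c^\infty(\Omega)$, the relations $A\,D^2u=DX$, $V\nabla u=\nabla f$ and $\operatorname{div}X=-f$ give
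$$\ell_\xi(\psi_0)+Q(\xi\cdot\nabla u,\psi_0)=\sum_{i,j}\int\partial_j(X_i\xi_j-\xi_iX_j)\,\partial_i\psi_0=0 .$$
By approximation in $W^{1,2}(B\cap\Omega)$, the left side also vanishes for $\psi_0=\psi$. Choosing $\xi=\zeta\nabla u/g^2$, we find $Q(\zeta,\psi)=0$ for all $\zeta\in C_c^1(B)$, whether or not $\zeta$ vanishes on $\partial\Omega$. Hence the extension of $\psi$ by zero solves an equation of the type in (R4) in $B$. So $\psi=0$ in $B$, and then in $O$ by (R4) again. ∎

## 3. Tangent vectors and a Sard lemma

Let $\mathcal E$ be the set of triples $z=(\theta,\lambda,u)$, where $(\lambda,u)$ is an eigenpair on $\Omega_\theta$ with $\|u\|_p=1$. We extend $u$ by zero and give $\mathcal E$ the metric of $\Theta\times\mathbb R\times L^p(\mathbb R^N)$, using $\sum2^{-j}|\theta_j-\theta_j'|$ on $\Theta$. By (R1), the sets $\mathcal E\cap\{\lambda\le i\}$ are compact, and convergence in $\mathcal E$ implies $C^1$ convergence after pulling back to a fixed domain. The *$n$-slice* of $z$ consists of the triples $z'$ with $\theta_j'=\theta_j$ for $j>n$.

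Fix $z\in\mathcal E$ and write $\Omega=\Omega_\theta$. Fix also a function $\chi$ with $1-\chi\in C_c^\infty(\Omega)$; outside Section 4 one may take $\chi=1$. For $\dot\theta\in\mathbb R^n$ put
$$\xi(\dot\theta)=\chi\sum_{j\le n}\dot\theta_j\,\xi_j\circ h_\theta^{-1}.$$
Let $\Xi$ be the space of all these fields, for all $n$. Its closure in $C^1(\overline\Omega)$ contains every field supported close to $\partial\Omega$. Let $T_n$ be the space of triples $(\dot\theta,\dot\lambda,\varphi)\in\mathbb R^n\times\mathbb R\times H_u$ such that
$$Q(\varphi,\psi)+\ell_{\xi(\dot\theta)}(\psi)=\dot\lambda\int a(u)\psi\qquad\text{for all }\psi\in H_u. \tag{3.1}$$
Clearly $\dim T_n\le n+1+\dim K$.

Let $z_k=(\theta^k,\lambda_k,v_k)\ne z$ converge to $z$ in its $n$-slice, and put $\xi^k=\xi(\theta^k-\theta)$. For large $k$, the diffeomorphism $\mathrm{id}+\xi^k$ maps $\Omega$ onto $\Omega_{\theta^k}$. We set
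$$\tilde v_k=v_k\circ(\mathrm{id}+\xi^k),\qquad w_k=\tilde v_k-u,$$
$$t_k=|\theta^k-\theta|+|\lambda_k-\lambda|+\Big(\int\Phi(g,\nabla w_k)+\Phi(m,w_k)\Big)^{1/2}.$$
Then $w_k\to0$ in $C^1(\overline\Omega)$ and $\operatorname{dist}(z_k,z)^p\le Ct_k$.

**Proposition 3.1.** *Along a subsequence, $t_k^{-1}(\theta^k-\theta,\lambda_k-\lambda,w_k)$ converges to some $(\dot\theta,\dot\lambda,\varphi)\in T_n$ with*
$$p\int a(u)\varphi+\int|u|^p\operatorname{div}\xi(\dot\theta)=0. \tag{3.2}$$
*The last component converges weakly in $H_u$ if $p>2$, and weakly in $W_0^{1,2}(\Omega)$ if $p<2$.*

*The limit is nonzero if $S(u)$ has empty interior, or if $|S(v_k)|\ge|S(u)|-\delta_0/\lambda$ for all $k$. Here $\delta_0>0$ depends only on $p$ and $\Omega_0$.*

*Proof.* Put $\varphi_k=w_k/t_k$. These functions are bounded in the stated space, so we may assume that they converge weakly to some $\varphi$. Let
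$$A_k=\int_0^1Da(\nabla u+\tau\nabla w_k)\,d\tau,\qquad V_k=\lambda\int_0^1a'(u+\tau w_k)\,d\tau .$$
Then $A_k^{1/2}\nabla\varphi_k$ and $V_k^{1/2}\varphi_k$ are bounded in $L^2$. On $\{ug\neq0\}$ their weak limits are $A^{1/2}\nabla\varphi$ and $V^{1/2}\varphi$. In particular $\varphi\in H_u$ also when $p<2$.

Let $\psi\in C_c^\infty(\Omega)$ if $p>2$, and let $\psi\in H_u$ if $p<2$. Pulling back the equation for $v_k$ and subtracting the equation for $u$ gives
$$\int A_k\nabla w_k\cdot\nabla\psi-V_kw_k\psi=-\ell_{\xi^k}(\psi)+(\lambda_k-\lambda)\int a(u)\psi+o(t_k). \tag{3.3}$$
By dominated convergence, $A_k^{1/2}\nabla\psi\to A^{1/2}\nabla\psi$ and $V_k^{1/2}\psi\to V^{1/2}\psi$ in $L^2$. For $p<2$ the domination is $A_k\le CA$ and $V_k\le CV$. The two limits vanish a.e. on $\{ug=0\}\cap S$. On the rest of $\{ug=0\}$ there is nothing to check, since that set is null. Dividing (3.3) by $t_k$, we obtain (3.1). In the same way the normalization gives (3.2).

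Suppose now that the limit is zero. Testing the difference of the two equations with $w_k$, we find
$$\int\Phi(g,\nabla w_k)\le C(p)\,\lambda\int\Phi(u,w_k)+o(t_k^2). \tag{3.4}$$
We shall deduce that the integral in the definition of $t_k$ is $o(t_k^2)$, which is a contradiction.

*The case $p<2$.* Outside any neighbourhood of $S$, the integral of $\Phi(u,w_k)\le t_k^2|u|^{p-2}\varphi_k^2$ is $o(t_k^2)$ by Rellich's theorem. Let $x_0\in S$, and let $\eta$ be a cutoff supported in $B_r(x_0)$ and equal to $1$ near $x_0$. Put $b_k=a(\tilde v_k)-a(u)$. By Lemma 2.2,
$$c\int\eta\,\Phi(u,w_k)\le\int\eta\,b_k(w_k-\bar w_k)+\bar w_k\int\eta\,b_k\le(\varepsilon+C_\varepsilon r^p)t_k^2+\bar w_k\int\eta\,b_k .$$
If $x_0\in\partial\Omega$, then $\bar w_k=0$. Otherwise $\bar w_k=O(t_k)$, and we test the difference of the equations with $\eta$. Since $\nabla\eta$ is supported away from $Z$, this gives $\int\eta\,b_k=o(t_k)$. Choosing first $\varepsilon$ and then $r$ small, we get $\int\Phi(u,w_k)=o(t_k^2)$, and (3.4) concludes the argument.

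*The case $p>N$.* Here $\Phi(s,t)\approx|s|^{p-2}|t|^2+|t|^p$. By Proposition 2.3, $\int G^{p-2}w_k^2=o(t_k^2)$. The functions $t_k^{-2/p}w_k$ are bounded in $W^{1,p}_0$, hence precompact in $C(\overline\Omega)$, and their limits vanish outside $S$. If $S$ has empty interior, then $\int|w_k|^p=o(t_k^2)$, and (3.4) applies.

Under the other assumption, $|S(\tilde v_k)\setminus S|\to0$ implies $|S\setminus S(\tilde v_k)|\le\delta_0/\lambda+o(1)$. Since $w_k=0$ on $S\cap S(\tilde v_k)$, Morrey's inequality gives
$$\int|w_k|^p\le C(p,\Omega_0)\,\frac{\delta_0}\lambda\int|\nabla w_k|^p+o(t_k^2).$$
For $\delta_0$ small, this term is absorbed in (3.4). ∎

The function $z\mapsto|S(u)|$ is upper semicontinuous. Hence the countably many sets
$$\mathcal E_{ij}=\{z\in\mathcal E:\ \lambda\le i,\ \ j\delta_0/i\le|S(u)|<(j+1)\delta_0/i\}$$
are $\sigma$-compact, and they cover $\mathcal E$. A *stratum* is a $\sigma$-compact subset $\Sigma$ of some $\mathcal E_{ij}$. The limits given by Proposition 3.1 for sequences in $\Sigma$ are nonzero. We call them the *tangent vectors* of $\Sigma$ at $z$.

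We say that $z\in\Sigma$ is *exceptional* in $\Sigma$ if, for some $n$ and $\chi$, the tangent vectors lie in a linear space $T\subset T_n$ with one of the following properties.

- **(a)** There is a subspace $W\subset T$ with $\dim T/W<n$ such that no nonzero element of $W$ is a limit of multiples of tangent vectors.
- **(b)** We have $\dim T\le n$, and the projection $\dot\theta:T\to\mathbb R^n$ is not onto.

**Lemma 3.2.** *Let $\Sigma$ be a stratum. For almost every $\theta$, no triple $(\theta,\lambda,u)$ is exceptional in $\Sigma$.*

*Proof.* Fix a countable family of functions $\eta\in C_c^\infty(\mathbb R^N)$ such that, for every open set $O$, those supported in $O$ separate $L^1_{\rm loc}(O)$. Call *observable* any rational linear combination of the functions $\theta_j$, $\lambda$ and $\int\eta u$ on $\mathcal E$. If $\eta$ is supported in $\Omega\setminus Z$, then
$$t_k^{-1}\int\eta\,(v_k-u)\to\int\eta\varphi+\int u\operatorname{div}(\eta\,\xi(\dot\theta)).$$
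These functionals, together with $\dot\theta$ and $\dot\lambda$, span $T^*$.

Let $z$ be exceptional. We can choose a map $P:\Sigma\to\mathbb R^{n'}$, with observable components, whose differential in this sense vanishes on no tangent vector. In case (a) we take $n'<n$ and a differential with kernel close to $W$. In case (b) we take $n'=n$ and a differential which is injective on $T$. By Proposition 3.1,
$$|\theta'-\theta|+\operatorname{dist}(z',z)^p\le C|P(z')-P(z)| \tag{3.5}$$
for all $z'\in\Sigma$ in the $n$-slice of $z$ with $\operatorname{dist}(z',z)\le1/C$, for some integer $C$. In case (b) there is also a unit vector $e$ such that
$$e\cdot(\theta'-\theta)=o(|P(z')-P(z)|)\quad\text{as }z'\to z\text{ in this set}. \tag{3.6}$$

There are countably many choices of $(n,P,C)$, so we fix one. Let $\Sigma'$ be the set of $z\in\Sigma$ which satisfy (3.5) and, if $n'=n$, also (3.6) for some $e$. Since $\Sigma$ is $\sigma$-compact, these are Borel conditions on $(z,e)$. Hence the projection of $\Sigma'$ to $\Theta$ is analytic, and so measurable. By Fubini's theorem it suffices to work in a single $n$-slice.

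Cover this slice of $\Sigma'$ by countably many pieces of diameter less than $1/C$. On each piece, (3.5) shows that $P$ has a continuous inverse and that $(\theta_1,\dots,\theta_n)=L\circ P$ for a Lipschitz map $L:\mathbb R^{n'}\to\mathbb R^n$. If $n'<n$, the image of $L$ is null. If $n'=n$, let $E$ be the image of the piece under $P$. By (3.6), $\det DL=0$ at every point of $E$ where $E$ has outer density one and $L$ is differentiable. The area formula gives $|L(E)|=0$. ∎

**Remark 3.3.** The same definitions and proof apply to quadruples $(\theta,\lambda,u_1,u_2)$ such that each $(\theta,\lambda,u_i)$ lies in a given stratum. One divides by the sum of the two quantities $t_k$, and obtains nonzero tangent vectors $(\dot\theta,\dot\lambda,\varphi_1,\varphi_2)$.

## 4. Separating critical sets

We first show that a separating critical set contains a ridge. Step 3 below adapts Caffarelli's directional monotonicity argument for the obstacle problem (see [PSU]).

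**Proposition 4.1.** *Let $B$ be a ball with $\overline B\subset\{u>0\}$. Suppose that $B\setminus Z$ is the disjoint union of two nonempty open sets $R$ and $D$. Then, in suitable Euclidean coordinates, there are a cylinder $\mathcal C=\{|x'|<\varrho,\ |x_N|<\varrho\}\Subset B$, a Lipschitz function $\gamma$ with $|\gamma|<\varrho/2$, and a constant $M$ with the following property. If $d=x_N-\gamma(x')$ and $U=M-u$, then in $\mathcal C$ we have $R=\{d>0\}$, $D=\{d<0\}$, and*
$$U\approx|d|^{p'},\qquad\operatorname{sgn}(d)\,\partial_NU\approx g\approx|d|^{p'-1},\qquad|D^2U|\le C|d|^{p'-2}. \tag{4.1}$$
*The cylinder can be taken from a fixed countable family.*

*Proof.* *Step 1: choice of a point.* Put $\nu=\nabla u/g$. By (2.1), in $B\setminus Z$ we have
$$\operatorname{div}(A\nabla g)=\kappa-Vg,\qquad\text{where }\ \kappa=g\sum_iA\nabla\nu_i\cdot\nabla\nu_i\approx g^{p-1}|D\nu|^2. \tag{4.2}$$
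The function $y=g^{p-1}=|X|$ is in $W^{1,2}(B)$, and $A\nabla g=\mathcal A\nabla y$ with $\mathcal A$ uniformly elliptic. Test (4.2) with $\eta\min\{(y/\varepsilon-1)^+,1\}$, where $\eta\ge0$, and let $\varepsilon\to0$. It follows that $\mu=\operatorname{div}(\mathcal A\nabla y)+Vg$ is a Radon measure in $B$ with $\mu\ge\kappa\,dx$. In particular $\kappa\in L^1_{\rm loc}(B)$.

By Federer's criterion, the essential boundary of $R$ in $B$ has positive $\mathcal H^{N-1}$ measure. It is contained in $Z$. By the density theorems for Hausdorff measure [EG], it contains a point $x_0$ such that, as $r\to0$,
$$\mu(B_r(x_0))=O(r^{N-1}),\qquad\int_{B_r(x_0)}\kappa=o(r^{N-1}). \tag{4.3}$$

In $B_{2r}(x_0)$ write $y=y_0-y_1+O(r^2)$, where $y_0\ge0$ is $\mathcal A$-harmonic and $y_1\ge0$ is the Green potential of $\mu$. This holds at every point because $y$ is continuous. The Green function is comparable to that of the Laplacian [LSW], so (4.3) gives $y_1(x_0)\le Cr$. Since $y(x_0)=0$, we get $y_0(x_0)\le Cr$. By Harnack's inequality, $y\le Cr$ in $B_r(x_0)$.

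*Step 2: blow-up.* Put $M=u(x_0)$ and $U_r(x)=r^{-p'}(M-u(x_0+rx))$. Choose a sequence $r\to0$ along which the density of $R$ in $B_r(x_0)$ tends to a number in $(0,1)$. By Step 1, we may assume that $U_r\to U_0$ in $C^1_{\rm loc}(\mathbb R^N)$, where $\Delta_pU_0=f_0:=\lambda M^{p-1}$. The convergence is locally $C^2$ on $\{\nabla U_0\neq0\}$.

By (4.3), on each component of this set $\nabla U_0$ has a constant direction $e$. The equation then gives $|\nabla U_0|^{p-1}=f_0(x\cdot e-s)$ for some constant $s$, so the component is a half-space. The critical set of $U_0$ has empty interior and contains $0$. Hence, after a rotation, $a(\nabla U_0)=f_0x_Ne_N$. By the choice of the radii, we may assume that compact subsets of $\{x_N>0\}$ eventually lie in the rescaled set $R$, and those of $\{x_N<0\}$ in the rescaled set $D$.

In the rest of the proof $U=U_r$, and $g,X,A,Z,R,D$ refer to $U_r$.

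*Step 3: monotonicity.* Let $\sigma=1$ on $R$ and $\sigma=-1$ on $D$, and put
$$k=\big(g+g^p/f_0-2\sigma\,\partial_NU\big)^+ .$$
In $B_1$, the functions $k$ are uniformly Hölder continuous, satisfy $k\le Cg$, and tend to zero uniformly as $r\to0$. The rescaled potential is $O(r^{p'})$. Therefore (2.1) and (4.2) give, on $\{k>0\}$,
$$\operatorname{div}(A\nabla k)\ge c\,g^{2p-4}|D^2U|^2-o(1)\ge c\,(\Delta_pU)^2-o(1)\ge c>0 .$$
Testing with $\eta^2(k-\varepsilon)^+$ and letting $\varepsilon\to0$, we get
$$\int\eta^2k\le C\int g^{p-2}k^2|\nabla\eta|^2\le C\int k^{\min\{2,p\}}|\nabla\eta|^2 .$$
Let $I(s)=\int_{B_s}k$. By Hölder continuity, $\sup_{B_s}k$ is bounded by a constant times a positive power of $I(s)$. Hence, for some $\beta>0$,
$$I(s)\le C(s'-s)^{-2}I(s')^{1+\beta}\qquad\text{for }1/2\le s<s'\le1 .$$
Since $I(1)\to0$, Stampacchia's lemma [St] gives $I(1/2)=0$ for small $r$. Thus $\sigma\,\partial_NU\ge g/2$ in $B_{1/2}$.

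*Step 4: the graph.* Let $e$ be a unit vector with $|e-e_N|<1/2$. Then $\sigma\,\partial_eU>0$ in $B_{1/2}\setminus Z$. We claim that one cannot have $x\in R$ and $x+s_0e\in D$ with $s_0>0$ and both points in $B_{1/2}$.

Otherwise, for small $b\in\mathbb R^N$, the maximum of $U(x+b+se)$ over $s\in[0,s_0]$ is attained at an interior point. There $\partial_eU=0$, and so $\nabla U=0$. This maximum is a Lipschitz function of $b$ with zero gradient a.e., so it is constant. Thus $U$ has a local maximum, which contradicts $\Delta_pU>0$ by the strong maximum principle.

The union of the cones $\{x+se:\ s>0,\ |e-e_N|<1/2\}$ over $x\in R\cap B_{1/2}$ is the epigraph of a Lipschitz function $\gamma$. By the claim, in $B_{1/2}$ the set $R$ lies above its graph $\Gamma$ and $D$ lies below it. So $\Gamma\subset Z$ there. By Step 2, $\gamma$ is small on $\{|x'|\le1/4\}$, and $U$ is constant on this part of $\Gamma$.

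*Step 5: estimates.* The function $h=|\partial_NU|^{p-1}\approx|X|$ is a Lipschitz function of $X$, so $h\in W^{1,2}$. On each side of $\Gamma$ we have $\partial_NX=\pm\tilde{\mathcal A}\nabla h$ a.e., with $\tilde{\mathcal A}$ uniformly elliptic, and $\operatorname{div}\partial_NX=O(r^{p'})$. Let $B_{2s}(x)\subset B_{1/2}\setminus\Gamma$. The divergence theorem for $X$ and Harnack's inequality for $h$ give
$$cs\le\sup_{B_s(x)}h\le Ch(x)+o(1)s^2 .$$
Hence $g\ge c|d|^{p'-1}$ in $B_{1/4}$. In particular $Z=\Gamma$ there, $0\in\Gamma$, and $U\ge c|d|^{p'}$.

Harnack's inequality for the $p$-Laplacian [Tr], in balls centred on $\Gamma$, gives $U\le C|d|^{p'}$. The interior $C^{1,\alpha}$ and Schauder estimates, in balls of radius comparable to $|d|$, give the remaining bounds in (4.1).

Finally, monotonicity holds in an open cone of directions. We may therefore move the centre, axis and radius of the cylinder slightly, into fixed countable dense sets. ∎

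We write $U^\pm=U1_{\{\pm d>0\}}$ and $F(s)=\lambda(M-s)^{p-1}$. By (R2), $\Delta_pU^+=F(U^+)1_{\{U^+>0\}}$. The next lemma shows that the free boundary of this problem depends on the solution in a Lipschitz way. The same statement holds for $U^-$.

**Lemma 4.2.** *Let $\omega=\{|x'-x_0'|<r_0,\ |d|<r_0\}\Subset\mathcal C$, and let $\varepsilon$ be small. Let $Y\in C^1(\overline\omega)$ be nonnegative and vanish where $d\le-\varepsilon^{1/(2p')}$. Assume that*
$$\Delta_pY=\tilde F\,1_{\{Y>0\}},\qquad|\tilde F-F(Y)|\le\varepsilon,\qquad|Y-U^+|\le\varepsilon .$$
*Then $U^+(x-C\varepsilon e_N)\le Y(x)\le U^+(x+C\varepsilon e_N)$ on $\omega\cap\{x'=x_0'\}$, with $C$ independent of $Y$ and $\varepsilon$.*

*Proof.* Take $x_0'=0$. Let $s(r)$ be the least $s\ge\varepsilon$ such that
$$U^+(x-se_N)\le Y(x)\le U^+(x+se_N)\qquad\text{in }\overline\omega\cap\{|x'|\le r\}.$$
By (4.1), $s(r_0)\le2\varepsilon^{1/(2p')}$. We claim that, for $0\le r<r'\le r_0$ and $l=r'-r$,
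$$s(r)\le\tfrac12s(r')+C\varepsilon\,l^{-8p'}. \tag{4.4}$$
The usual iteration lemma [Gi, Lemma 6.1] then gives $s(0)\le C\varepsilon$.

If $l^{8p'}\le\varepsilon$, then (4.4) is trivial. Otherwise $s=s(r')$ satisfies $s/l^2\le2\varepsilon^{1/(4p')}$. Put $\delta=c_1l^2$ and $b=s/2+C_1\varepsilon\delta^{1-p'}$. We may assume that $b\le s$, and it suffices to prove $s(r)\le b$. Choose a smooth function $\tau(x')$ with values in $[b,2s]$ such that
$$\tau=b\ \text{ for }|x'|\le r,\qquad\tau=2s\ \text{ for }|x'|=r',\qquad|D\tau|+|D^2\tau|\le Cs/l^2 .$$
In the strip $\{|x'|<r',\ |d|<\delta\}$ consider the barriers
$$\Psi_\pm(x)=(1\mp C_2s/l^2)\,U^+(x\pm\tau(x')e_N).$$
By (4.1), $g^{p-2}|D^2U|$ is bounded. Hence the change of variables alters the $p$-Laplacian by $O(s/l^2)$. Since $F$ is positive, we can fix $C_2$ so large that $\Delta_p\Psi_-\ge\tilde F$ on $\{\Psi_->0\}$ and $\Delta_p\Psi_+\le\tilde F$ everywhere.

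We have $\partial_NU^+\ge cU^+/\delta$ for $d\le2\delta$. So, if $c_1$ is small,
$$\Psi_-(x)\le U^+(x-(\tau-s/2)e_N),\qquad\Psi_+(x)\ge U^+(x+(\tau-s/2)e_N).$$
It follows that $\Psi_-\le Y\le\Psi_+$ on the boundary of the strip. On the lateral part this holds by the definition of $s$. On $\{d=-\delta\}$ all three functions vanish. On $\{d=\delta\}$ it follows from $|Y-U^+|\le\varepsilon$ and (4.1), if $C_1$ is large.

Testing with $(\Psi_--Y)^+$ and $(Y-\Psi_+)^+$ gives $\Psi_-\le Y\le\Psi_+$ in the strip. Thus $U^+(x-be_N)\le Y\le U^+(x+be_N)$ for $|x'|\le r$ and $|d|\le\delta$. For $|d|\ge\delta$, this inequality holds for the same reasons as on the top and bottom of the strip. ∎

For a cylinder $\mathcal C$ in the countable family and $l\in\mathbb N$, let $\mathcal E(\mathcal C,l)$ be the set of $(\theta,\lambda,v)\in\mathcal E$ such that $\overline{\mathcal C}\subset\Omega_\theta$ and
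$$l^{-1}|x_N-\gamma_v(x')|^{p'}\le M_v-v\le l\,|x_N-\gamma_v(x')|^{p'}\quad\text{in }\mathcal C,$$
for some constant $M_v$ and some $l$-Lipschitz function $\gamma_v$ with $|\gamma_v|\le\varrho/2$. This set is locally closed, so $\mathcal E_{ij}\cap\mathcal E(\mathcal C,l)$ is a stratum.

**Proposition 4.3.** *Let $z=(\theta,\lambda,u)\in\Sigma=\mathcal E_{ij}\cap\mathcal E(\mathcal C,l)$, with $u>0$ on $\overline{\mathcal C}$, and assume (4.1). Suppose that $\mathcal C\cap\{d>0\}=\mathcal C\cap R$, where $R$ is a component of $\overline\Omega\setminus Z$ which meets $\partial\Omega$. Then $z$ is exceptional in $\Sigma$.*

*Proof.* Take $\chi=0$ on $\overline{\mathcal C}$, so that $w_k=v_k-u$ in $\mathcal C$. Let $\Gamma=\mathcal C\cap\{d=0\}$ and $q=\dim K+2$. For large $n$ we shall find a $q$-dimensional space $W\subset T_n$ with the property required in (a). This suffices, since $\dim T_n/W\le n-1$.

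Let $\mathcal G$ be the space of all $\varphi$ such that $(\dot\theta,0,\varphi)\in T_n$ for some $n$ and $\dot\theta$. It contains $K$. We use the following form of the Runge duality argument of [La]:
$$\text{if }\Lambda\in H_u^*\text{ annihilates }\mathcal G,\text{ then }\Lambda=Q(\psi,\cdot)\text{ for some }\psi\text{ with }\ell_\xi(\psi)=0\text{ for all }\xi\in\Xi. \tag{4.5}$$
Indeed, Proposition 2.3 gives $\psi$ with $Q(\psi,\cdot)=\Lambda$. If $\xi\in\Xi$ and $\ell_\xi$ vanishes on $K$, then $\ell_\xi=-Q(\varphi,\cdot)$ for some $\varphi\in\mathcal G$, and so $\ell_\xi(\psi)=-\Lambda(\varphi)=0$. Since $\dim K<\infty$, we can subtract an element of $K$ from $\psi$ to obtain (4.5).

*Step 1: tangent vectors are constant on $\Gamma$.* Let $z_k\to z$ in $\Sigma$, with data $M_k$ and $\gamma_k$. Then $\gamma_k\to\gamma$ uniformly, and
$$w_k(x',\gamma(x'))\le M_k-M\le w_k(x',\gamma_k(x')).$$
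Let $E_k$ be the region between the two graphs. Then
$$\int|w_k(x',\gamma(x'))-(M_k-M)|\,dx'\le\int_{E_k}|\nabla w_k|=o(t_k).$$
For $p<2$ the last estimate follows from the $W^{1,2}$ bound. For $p>2$ it follows from $g^{2-p}\in L^1(\mathcal C)$, which also shows that $H_u$ embeds in $W^{1,1}(\mathcal C)$. Hence every tangent vector has constant trace $\varphi|_\Gamma=\lim(M_k-M)/t_k$.

*Step 2: the case $p>3/2$.* By Step 1, it suffices to show that the traces on $\Gamma$ of the elements of $\mathcal G$ form an infinite dimensional space. We then let $W$ be spanned by $q$ vectors whose traces are independent modulo constants.

Consider the functionals $\Lambda_b(\varphi)=\int b(x')\varphi(x',\gamma(x'))\,dx'$, with $b$ continuous and compactly supported. Since $p>3/2$, the weight $g^{p-2}\approx|d|^{2-p'}$ is integrable in $\mathcal C$. So $C_c^\infty(\mathcal C)\subset H_u$, and $b\mapsto\Lambda_b$ is injective.

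Suppose that the space of traces is finite dimensional. Then an infinite dimensional space of functionals $\Lambda_b$ annihilates $\mathcal G$. By (4.5) and Lemma 2.4, each of them equals $Q(\psi,\cdot)$ for some $\psi$ which vanishes in $R$. Such a $\psi$ has zero trace on $\Gamma$, so $Q(\psi,\psi)=\Lambda_b(\psi)=0$. Thus $Q$ vanishes on an infinite dimensional space, contrary to Proposition 2.3.

In the remaining steps $p\le3/2$, and so $N=2$.

*Step 3: equicontinuity.* Consider functions $\varphi$, bounded in $W^{1,2}$ on an open subset of $\mathcal C$, which solve equations $-\operatorname{div}(\mathcal A\nabla\varphi)=b$ with $\mathcal A\ge cI$ and $b$ bounded in $L^2$. Stampacchia's truncation argument uses only the lower bound on $\mathcal A$, and gives
$$\operatorname{osc}_{B_r}\varphi\le\operatorname{osc}_{\partial B_r}\varphi+Cr .$$
By the Courant–Lebesgue lemma, such a family is locally equicontinuous. Hence $w_k/t_k\to\varphi$ locally uniformly in $\mathcal C$. Likewise, the last components of elements of $T_n$ are continuous in $\mathcal C$, and for elements of $\mathcal G$ local $W^{1,2}$ convergence in $\mathcal C$ implies locally uniform convergence.

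*Step 4: the two sides must move together.* Choose $q$ sets $\omega_j=\{|x'-x_j'|<3r_0,\ |d|<3r_0\}\Subset\mathcal C$ with disjoint closures. Let $\omega_j'$ be defined in the same way with $2r_0$. We claim that there is $\eta>0$ such that no tangent vector satisfies
$$|\dot\lambda|+\|\varphi-\alpha\,\partial_NU^+\|_{L^\infty(\omega_j')}<\eta|\alpha| \tag{4.6}$$
for some $j$ and some $\alpha\in\mathbb R$.

Assume (4.6). Put $Y_k=M_k-v_k$, and let $Y_k^+$ and $Y_k^-$ be its parts above and below the graph of $\gamma_k$. By Steps 1 and 3, for large $k$,
$$|Y_k-U^+(\cdot-\alpha t_ke_N)-U^-|\le2\eta|\alpha|t_k\qquad\text{in }\omega_j' .$$
On the graph of $\gamma_k$, both $U^+(\cdot-\alpha t_ke_N)$ and $U^-$ are therefore at most $2\eta|\alpha|t_k$. In particular $|\gamma_k-\gamma|=O(t_k^{1/p'})$. By monotonicity in $x_N$, we also get
$$|Y_k^+-U^+(\cdot-\alpha t_ke_N)|\le4\eta|\alpha|t_k,\qquad|Y_k^--U^-|\le4\eta|\alpha|t_k .$$
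By (R2), $\Delta_pY_k^\pm=\lambda_k(M_k-Y_k^\pm)^{p-1}1_{\{Y_k^\pm>0\}}$. So Lemma 4.2 applies to $Y_k^+(\cdot+\alpha t_ke_N)$ and to $Y_k^-$, with $\varepsilon=C\eta|\alpha|t_k$. At the point $x_j'$ it gives
$$|\gamma_k-\gamma-\alpha t_k|\le C\eta|\alpha|t_k\qquad\text{and}\qquad|\gamma_k-\gamma|\le C\eta|\alpha|t_k .$$
This is impossible if $2C\eta<1$.

*Step 5: the linearized problem moves one side alone.* Let $\omega=\bigcup_j\omega_j$. We show that each function $1_{\omega_j}\partial_NU^+$ lies in the closure of $\mathcal G|_\omega$ in $W^{1,2}(\omega)$.

Let $\Lambda\in W^{1,2}(\omega)^*$ annihilate $\mathcal G$, and take $\psi$ as in (4.5). The set $R\setminus\overline\omega$ is connected, so $\psi$ vanishes there by Lemma 2.4. Since $p\le3/2$, we have $g^{p-2}\ge c/|d|$ in $\mathcal C$. Hence the integral of $|\nabla\psi|^2$ over $\{d=s\}$ tends to zero along a sequence $s\to0$, and the trace of $\psi$ on $\Gamma$ is constant. This constant is zero. Consequently $\psi_j=\psi1_{\omega_j\cap R}$ belongs to $W^{1,2}$ and has compact support in $\mathcal C$.

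Let $\zeta\in C_c^\infty(\mathcal C)$ equal $1$ near $\overline\omega_j$ and $0$ on the other sets $\omega_i$. By (4.1), $\zeta\,\partial_NU^+\in H_u$. Therefore
$$\Lambda(1_{\omega_j}\partial_NU^+)=Q(\psi,\zeta\,\partial_NU^+)=-\int\partial_NX\cdot\nabla\psi_j+\int\psi_j\,\partial_Nf=0 .$$
The assertion follows from the Hahn–Banach theorem.

By Step 3, there are thus vectors $(\dot\theta^i,0,\varphi_i)\in T_n$, $i=1,\dots,q$, for a common large $n$, such that
$$\|\varphi_i-\delta_{ij}\,\partial_NU^+\|_{L^\infty(\omega_j')}<\eta/q\qquad\text{for all }i,j .$$
Let $W$ be their span. A nontrivial combination with coefficients $\alpha_i$ satisfies (4.6) for an index $j$ with $|\alpha_j|$ maximal. Condition (4.6) is open in $T_n$ and invariant under scaling. By Step 4, $W$ has the required property. ∎

## 5. Proof of the main results

We apply Lemma 3.2 and Remark 3.3 to three countable families: the strata $\mathcal E_{ij}$, the strata $\mathcal E_{ij}\cap\mathcal E(\mathcal C,l)$, and the sets of quadruples formed from two strata $\mathcal E_{ij}$. Fix $\theta$ outside all the resulting null sets, and let $z=(\theta,\lambda,u)\in\mathcal E$.

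**Lemma 5.1.** *The set $\overline\Omega\setminus Z$ is connected, and $K=\mathbb Ru$.*

*Proof.* Let $O$ be a component of $\overline\Omega\setminus S$. By (R2), $u1_O$ is a $C^1$ eigenfunction, and it belongs to $K$. By (R3), $O$ meets $\partial\Omega$. Let $R$ be a component of $O\setminus Z$ which meets $\partial\Omega$, and put $D=O\setminus(Z\cup R)$.

Suppose that $D\ne\emptyset$. The set $O\cap\Omega$ is connected and $|O\cap Z|=0$. Hence $\overline R$ and $\overline D$ meet at a point of $O\cap\Omega$. This point lies in $Z\setminus S$. Changing the sign of $u$ if necessary, we may assume that $u>0$ there. Then Propositions 4.1 and 4.3 show that $z$ is exceptional in one of our strata, contrary to the choice of $\theta$. Thus $O\setminus Z=R$.

Every component of $\overline\Omega\setminus Z$ therefore meets $\partial\Omega$. By Lemma 2.4, the functionals $\ell_\xi$ with $\xi\in\Xi$ separate the points of $K$. Let $k=\dim K$. For large $n$, equation (3.1) with $\psi\in K$ imposes $k$ independent conditions on $(\dot\theta,\dot\lambda)$. So these pairs lie in a space of dimension $n+1-k$.

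Let $T\subset T_n$ be the subspace defined by (3.2). Then $\dim T\le(n+1-k)+(k-1)=n$. If $k\ge2$, then $T$ has property (b), which is excluded. Hence $K=\mathbb Ru$. In particular there is only one component $O$. ∎

**Lemma 5.2.** *The eigenvalue $\lambda$ is simple.*

*Proof.* Let $u_1,u_2$ be normalized eigenfunctions for $\lambda$. Consider the space $T$ of vectors $(\dot\theta,\dot\lambda,\varphi_1,\varphi_2)$ which satisfy (3.1) and (3.2) for both of them. By (2.6),
$$\dot\lambda=-(p-1)\int_{\partial\Omega}|\nabla u_i|^p\,\xi(\dot\theta)\cdot\mathbf n,\qquad i=1,2. \tag{5.1}$$
By Lemma 5.1, $\dot\theta$ determines the whole vector. If $|\nabla u_1|\not\equiv|\nabla u_2|$ on $\partial\Omega$, then $\dim T<n$ for large $n$. This is property (a) with $W=0$, which is excluded.

So $|\nabla u_1|=|\nabla u_2|$ on $\partial\Omega$. After changing the sign of $u_2$, we have $\nabla u_1=\nabla u_2\ne0$ on an open piece of $\partial\Omega$. Near any point where $\nabla u_1=\nabla u_2\neq0$, the difference $u_1-u_2$ solves a linear equation of the type in (R4). Extending it by zero across the boundary piece, we see that it vanishes near that piece. By (R4) and connectedness, $u_1=u_2$ in $\Omega\setminus Z(u_1)$. Since $u_1=0$ a.e. on $Z(u_1)$ and $\|u_1\|_p=\|u_2\|_p$, we conclude that $u_1=u_2$. ∎

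*Proof of Theorems 1.1 and 1.2.* Simplicity is Lemma 5.2. Let $z_k\ne z$ converge to $z$, all with the same $\theta$. Any limit in Proposition 3.1 has $\dot\theta=0$. Then $\dot\lambda=0$ by (5.1), $\varphi\in\mathbb Ru$ by Lemma 5.1, and $\varphi=0$ by (3.2). By the second part of Proposition 3.1, such a sequence cannot lie in a set $\mathcal E_{ij}$ containing $z$, and it cannot exist at all if $S(u)$ has empty interior.

By the first statement, the normalized eigenpairs on $\Omega_\theta$ form a countable union of discrete subsets of a separable space. So there are countably many. If a sequence of other eigenvalues tends to $\lambda$, then by compactness and simplicity a subsequence of their normalized eigenfunctions tends to $\pm u$. By the second statement, $u$ then vanishes on an open set. This proves Theorem 1.2.

If $N=2$, then $S(u)$ is finite by Lemma 2.1. So the closed set $\sigma_p(\Omega_\theta)\subset(0,\infty)$ has no accumulation point. It is unbounded by [GP]. This proves Theorem 1.1. ∎

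*Proof of Theorem 1.3.* Part (i) follows from Proposition 2.3 and Lemma 5.1. For (ii), the set of $\theta$ with $\bar\lambda\in\sigma_p(\Omega_\theta)$ is the projection of a compact set, so it is closed. Let $\theta$ belong to it and be chosen as at the beginning of this section. Tangent vectors of the stratum $\mathcal E_{ij}\cap\{\lambda=\bar\lambda\}$ have $\dot\lambda=0$. By (5.1), (R3) and Lemma 5.1, for large $n$ they lie in a space of dimension less than $n$. So the points of this stratum over $\theta$ are exceptional, and Lemma 3.2 shows that such $\theta$ form a null set. ∎

## Appendix A

Mercuri [Me] proved, by quasiconformal methods, that a nontrivial planar solution of an equation such as (1.1) cannot vanish on an open set or to infinite order. We need a two-sided estimate which holds up to the boundary. We obtain it from the Beltrami equation for the stress field $X$, which is also the tool of [Me], and from the iteration of Hartman and Wintner [HW]. The facts on quasiconformal maps used below are in [AIM].

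*Proof of Lemma 2.1.* Identify $\mathbb R^2$ with $\mathbb C$ and let $x_0=0$. If $x_0\in\partial\Omega$, flatten the boundary by a conformal map $\Psi$, smooth up to the boundary. The transformed function solves
$$-\operatorname{div}(|\Psi'|^{2-p}a(\nabla u))=\lambda|\Psi'|^2a(u).$$
Its odd reflection is $C^1$ and solves the same equation with the evenly reflected coefficients, which are Lipschitz. In both cases we thus have, in a disc around $0$,
$$|\operatorname{div}X|\le C(|X|+|u|^{p-1}).$$

By (R2), $X\in W^{1,2}$. Where $X\ne0$, the matrix $DX=A\,D^2u$ is conjugate to a symmetric matrix through $A^{1/2}$, whose condition number is bounded. Hence $|DX|^2\le C((\operatorname{div}X)^2-2\det DX)$ a.e. So the function $X_*=X_1-iX_2$ satisfies
$$|\bar\partial X_*-\mu\,\partial X_*|\le C|\operatorname{div}X|,\qquad\|\mu\|_\infty<1 .$$

Let $\tau$ be a quasiconformal map of $\mathbb C$ with Beltrami coefficient $\mu$ and $\tau(0)=0$. There is $q>2$ with $D\tau^{-1}\in L^q_{\rm loc}$, and we may assume that $\delta=1-2/q$ is irrational. Put $Y=X_*\circ\tau^{-1}$. Morrey's inequality on the disc of radius $|\zeta|$ gives $|u\circ\tau^{-1}(\zeta)|^{p-1}\le C\sup_{|y|\le|\zeta|}|Y(y)|$. By the chain rule,
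$$|\bar\partial Y(\zeta)|\le b(\zeta)\sup_{|y|\le|\zeta|}|Y(y)|,\qquad b=C|D\tau^{-1}|\in L^q. \tag{A.1}$$

Suppose that $Y=O(|\zeta|^n)$, which is true for $n=0$. Then $Y_n=Y/\zeta^n$ is bounded and also satisfies (A.1). In a small disc $B_r$, it is the sum of a holomorphic function and the Cauchy transform of $1_{B_r}\bar\partial Y_n$. In particular it is continuous.

Assume that $Y_n(0)=0$ and $Y_n=O(|\zeta|^\beta)$, where $\beta\in[0,1)$ is a multiple of $\delta$. By Hölder's inequality,
$$|Y_n(\zeta)|\le C|\zeta|+C|\zeta|\int_{B_r}\frac{b(y)\,|y|^{\beta-1}}{|y-\zeta|}\,dy\le C|\zeta|^{\min\{1,\beta+\delta\}} .$$
After finitely many steps we get $Y=O(|\zeta|^{n+1})$. Thus either $Y_n(0)\ne0$ for some $n\ge1$, or $Y=O(|\zeta|^n)$ for all $n$.

In the second case, fix $r$ so small that the Cauchy transform above is at most $\frac14\sup_{B_r}|Y_n|$, for every $n$. The maximum principle for the holomorphic part gives $\sup_{B_r}|Y_n|\le2\sup_{\partial B_r}|Y_n|$. Hence $|Y(\zeta)|\le C(|\zeta|/r)^n$ for all $n$, and $Y=0$ in $B_r$.

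Every point of $S$ is therefore either isolated in $S$, or interior to $S$ relative to $\overline\Omega$. The relative interior of $S$ is then open and closed, hence empty. So $S$ is finite, and near each of its points $g^{p-1}\approx|\tau|^n$ with $n\ge1$. The stated inequality follows from the power quasisymmetry of $\tau$. ∎

## Bibliography

- [Al] G. Alessandrini, *Strong unique continuation for general elliptic equations in 2D*, J. Math. Anal. Appl. **386** (2012), 669–676.
- [An] A. Anane, *Simplicité et isolation de la première valeur propre du $p$-laplacien avec poids*, C. R. Acad. Sci. Paris Sér. I **305** (1987), 725–728.
- [AT] A. Anane and N. Tsouli, *On the second eigenvalue of the $p$-Laplacian*, Pitman Res. Notes Math. Ser. **343** (1996), 1–9.
- [AIM] K. Astala, T. Iwaniec and G. Martin, *Elliptic Partial Differential Equations and Quasiconformal Mappings in the Plane*, Princeton Univ. Press, 2009.
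- [Bo] V. Bobkov, *Non-Ljusternik–Schnirelman eigenvalues of the pure $p$-Laplacian exist*, arXiv:2604.01138.
- [B] N. Borgia, *Variational and Geometric Analysis for Quasilinear Elliptic Equations and Systems*, Ph.D. thesis, Università di Bari, 2026, arXiv:2605.31165.
- [BF] L. Brasco and G. Franzina, *A pathological example in nonlinear spectral theory*, Adv. Nonlinear Anal. **8** (2019), 707–714.
- [CES] D. Castorina, P. Esposito and B. Sciunzi, *Spectral theory for linearized $p$-Laplace equations*, Nonlinear Anal. **74** (2011), 3606–3613.
- [CM] A. Cianchi and V. Maz'ya, *Second-order two-sided estimates in nonlinear elliptic problems*, Arch. Ration. Mech. Anal. **229** (2018), 569–599.
- [CDS] S. Cingolani, M. Degiovanni and B. Sciunzi, *Weighted Sobolev spaces and Morse estimates for quasilinear elliptic equations*, J. Funct. Anal. **286** (2024), 110346.
- [CDV] S. Cingolani, M. Degiovanni and G. Vannella, *Amann–Zehnder type results for $p$-Laplace problems*, Ann. Mat. Pura Appl. **197** (2018), 605–640.
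- [Co] M. J. Colbrook, *Finiteness and exponential growth of full graph $p$-spectra*, arXiv:2609.20291.
- [DS] L. Damascelli and B. Sciunzi, *Regularity, monotonicity and symmetry of positive solutions of $m$-Laplace equations*, J. Differential Equations **206** (2004), 483–515.
- [DMS] M. Degiovanni, A. Musesti and M. Squassina, *On the regularity of solutions in the Pucci–Serrin identity*, Calc. Var. Partial Differential Equations **18** (2003), 317–334.
- [DE] L. Diening and F. Ettwein, *Fractional estimates for non-differentiable elliptic systems with general growth*, Forum Math. **20** (2008), 523–556.
- [DR] P. Drábek and S. B. Robinson, *Resonance problems for the $p$-Laplacian*, J. Funct. Anal. **169** (1999), 189–200.
- [EG] L. C. Evans and R. F. Gariepy, *Measure Theory and Fine Properties of Functions*, CRC Press, 1992.
- [FZ] A. Figalli and Y. R.-Y. Zhang, *Sharp gradient stability for the Sobolev inequality*, Duke Math. J. **171** (2022), 2407–2459.
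- [FNSS] S. Fučík, J. Nečas, J. Souček and V. Souček, *Spectral Analysis of Nonlinear Operators*, Lecture Notes in Math. 346, Springer, 1973.
- [GP] J. García Azorero and I. Peral, *Existence and nonuniqueness for the $p$-Laplacian: nonlinear eigenvalues*, Comm. Partial Differential Equations **12** (1987), 1389–1430.
- [GL] N. Garofalo and F.-H. Lin, *Unique continuation for elliptic operators: a geometric-variational approach*, Comm. Pure Appl. Math. **40** (1987), 347–366.
- [Gi] E. Giusti, *Direct Methods in the Calculus of Variations*, World Scientific, 2003.
- [HW] P. Hartman and A. Wintner, *On the local behavior of solutions of non-parabolic partial differential equations*, Amer. J. Math. **75** (1953), 449–476.
- [La] P. D. Lax, *A stability theorem for solutions of abstract differential equations, and its application to the study of the local behavior of solutions of elliptic equations*, Comm. Pure Appl. Math. **9** (1956), 747–766.
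- [Lie] G. M. Lieberman, *Boundary regularity for solutions of degenerate elliptic equations*, Nonlinear Anal. **12** (1988), 1203–1219.
- [Lin] P. Lindqvist, *On the equation $\operatorname{div}(|\nabla u|^{p-2}\nabla u)+\lambda|u|^{p-2}u=0$*, Proc. Amer. Math. Soc. **109** (1990), 157–164.
- [LSW] W. Littman, G. Stampacchia and H. F. Weinberger, *Regular points for elliptic equations with discontinuous coefficients*, Ann. Scuola Norm. Sup. Pisa **17** (1963), 43–77.
- [Me] C. Mercuri, *Unique continuation, nonexistence and bubbling for the critical $p$-Laplace equation in the plane*, arXiv:2609.34204; Part II, arXiv:2611.06694.
- [Mi] A. M. Micheletti, *Perturbazione dello spettro dell'operatore di Laplace, in relazione ad una variazione del campo*, Ann. Scuola Norm. Sup. Pisa **26** (1972), 151–169.
- [PAO] K. Perera, R. P. Agarwal and D. O'Regan, *Morse Theoretic Aspects of $p$-Laplacian Type Operators*, Amer. Math. Soc., 2010.
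- [PSU] A. Petrosyan, H. Shahgholian and N. Uraltseva, *Regularity of Free Boundaries in Obstacle-Type Problems*, Amer. Math. Soc., 2012.
- [Sa] S. Sarsa, *Note on an elementary inequality and its application to the regularity of $p$-harmonic functions*, Ann. Fenn. Math. **47** (2022), 139–153.
- [ST] J.-C. Saut and R. Temam, *Generic properties of nonlinear boundary value problems*, Comm. Partial Differential Equations **4** (1979), 293–319.
- [St] G. Stampacchia, *Le problème de Dirichlet pour les équations elliptiques du second ordre à coefficients discontinus*, Ann. Inst. Fourier **15** (1965), 189–257.
- [Tr] N. S. Trudinger, *On Harnack type inequalities and their application to quasilinear elliptic equations*, Comm. Pure Appl. Math. **20** (1967), 721–747.
- [U] K. Uhlenbeck, *Generic properties of eigenfunctions*, Amer. J. Math. **98** (1976), 1059–1078.

**Mathematics Subject Classification:** 35P30, 35J92, 35B30, 35R35, 58E05.

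**Key words:** $p$-Laplacian, discrete spectrum, generic simplicity, nonresonance, domain perturbation, free boundary.
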